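\documentclass[10pt,letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[unicode,bookmarksnumbered]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\bB}{\mathbb B}
\newcommand{\bS}{\mathbb S}
\newcommand{\bW}{\mathbb W}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Sharp weighted estimates for H\"ormander operators]
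{Sharp weighted estimates for H\"ormander operators and eigenfunctions on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mu$ be a measure on a compact surface which gives every geodesic rectangle $P$ mass at most $|P|^\theta$, where $1/2\le\theta\le1$. We prove that Laplace eigenfunctions of frequency $R$ satisfy $\|u\|_{L^p(\mu)}\lesssim R^{1/2-2\theta/p}\|u\|_2$ for $p>6\theta$, and the same bound with an $R^\eps$ loss for $p=6\theta$. The exponent and the range of $p$ are sharp. This follows from a weighted $L^3$ estimate for all planar H\"ormander operators. That estimate also gives the weighted broad $L^2$ inequality on Katz--Tao sets for these operators, with the optimal exponent $1/6$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $U\subseteq\R^2$ be open, let $I$ be an open interval, and let $\phi\in C^\infty(U\times I)$ be a real phase satisfying the Carleson--Sj\"olin condition
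\begin{equation}\label{eq:CS}
 \det\bigl(\partial_\xi\nabla_x\phi,\ \partial_\xi^2\nabla_x\phi\bigr)\neq0 .
\end{equation}
For $b\in C_c^\infty(U\times I)$ and $R\ge2$, the associated H\"ormander operator \cite{CS72,Ho73} is
\[
 E_Rf(x)=\int e^{i\Phi(x,\xi)}b(x/R,\xi)f(\xi)\dd\xi,\qquad \Phi(x,\xi)=R\phi(x/R,\xi).
\]
Phases linear in $x$ give the Fourier extension operators of curves with nonzero curvature. Phases built from a Riemannian distance give the operators which reproduce eigenfunctions on a surface. We ask for which measures $\mu$ and exponents $p$ one has
\begin{equation}\label{eq:general}
 \|E_Rf\|_{L^p(\mu)}\lesssim\|f\|_2 .
\end{equation}

For Lebesgue measure the range is the Stein--Tomas range $p\ge6$. For the class of one-dimensional measures, Knapp's example still forces $p\ge4$. Wu \cite{Wu25} found that the broad part of an extension operator does better.

\begin{definition}
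Let $\Sigma$ be a finitely overlapping family of intervals of length $K^{-1}$, and put $f_\sigma=f\mathbf 1_\sigma$. For $A\in\mathbb N$, let $\Br_AE_Rf(x)$ be the $A$-th largest of the numbers $|E_Rf_\sigma(x)|$, $\sigma\in\Sigma$, or zero if $\#\Sigma<A$.
\end{definition}

Let $X$ be a union of unit balls obeying the one-dimensional Katz--Tao condition $|X\cap B(x,r)|\lesssim r$ for $r\ge1$. For extension operators, with $A$ and $K$ small powers of $R$, Wu proved
\begin{equation}\label{eq:Wu}
 \|\Br_AE_Rf\|_{L^2(X)}\lesssim R^\eps|X|^{\alpha}\|f\|_2
\end{equation}
with $\alpha=2/9$, which corresponds to $p=18/5$. He applied it to circular means and to maximal Schr\"odinger estimates. Sets of other dimensions were treated in \cite{CGL26,CGLW26}. Zhao and Zhao \cite{ZZ26} reached $\alpha=13/62$ and conjectured that $\alpha=1/6$, or $p=3$, holds for the parabola. All these results concern phases linear in $x$. O'Regan, Wu and Yi \cite[Section~1]{OWY26} proposed finding an analogue for H\"ormander operators, as a tool for studying the distribution of eigenfunctions.

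We prove a linear estimate with $p=3$, valid for every phase and every measure. It is stated in terms of the following curved rectangles.

\begin{definition}\label{def:rect}
Write $y_\xi(x)=\partial_\xi\Phi(x,\xi)$ and $z_\xi(x)=\partial_\xi^2\Phi(x,\xi)$. For $1\le r_1\le r_2$, an $r_1\times r_2$ rectangle with direction $\xi$ is a set
\[
 P=\{x:\ |y_\xi(x)-y_*|\le r_1,\ |z_\xi(x)-z_*|\le r_2\},\qquad y_*,z_*\in\R .
\]
For a positive Borel measure $\mu$, let $[\mu]_\theta=\sup_P\mu(P)/(r_1r_2)^\theta$, the supremum being taken over all rectangles.
\end{definition}

\begin{theorem}\label{thm:main}
For every $\eps>0$,
\begin{equation}\label{eq:main}
 \int|E_Rf|^3\dd\mu\le C_\eps R^\eps[\mu]_{1/2}\|f\|_2^3 .
\end{equation}
More generally, let $1/2\le\theta\le1$. Then
\begin{equation}\label{eq:main-theta}
 \int|E_Rf|^p\dd\mu\le C_{p,\theta}[\mu]_\theta\|f\|_2^p\qquad\text{for }p>6\theta,
\end{equation}
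and for $p=6\theta$ the same holds with $C_\eps R^\eps$ in place of $C_{p,\theta}$.
\end{theorem}

Our first application extends Sogge's theorem \cite{So88} on surfaces to fractal measures. A geodesic $r_1\times r_2$ rectangle is the $r_1$-neighborhood of a geodesic segment of length $r_2$.

\begin{theorem}\label{thm:eigen}
Let $\mathcal M$ be a smooth compact Riemannian surface without boundary, and let $-\Delta u=R^2u$ with $R\ge2$. Let $1/2\le\theta\le1$. Suppose that $\mu(P)\le(r_1r_2)^\theta$ for every geodesic $r_1\times r_2$ rectangle $P$ with $R^{-1}\le r_1\le r_2\le1$. Then
\begin{equation}\label{eq:eigen}
 \|u\|_{L^p(\mu)}\le C_{\mathcal M,p,\theta}\,R^{\frac12-\frac{2\theta}p}\|u\|_{L^2(\mathcal M)}\qquad\text{for }p>6\theta .
\end{equation}
For $p=6\theta$ the same holds with an additional factor $C_\eps R^\eps$.
\end{theorem}

By Fubini's theorem, the hypothesis holds up to a constant if $\mu$ is, in some chart, a product of two $\theta$-Frostman measures. For instance, $\|u\|_{L^3(\mu)}\lesssim R^{1/6+\eps}\|u\|_2$ for a product of two $1/2$-Frostman measures. Restriction of eigenfunctions to Frostman measures was studied by Eswarathasan and Pramanik \cite{EP22} and by Gao, Miao and Xi \cite{GMX}, following the work of Burq, G\'erard and Tzvetkov \cite{BGT07} on submanifolds. If $\mu$ is only known to be $2\theta$-Frostman, Gaussian beams show that \eqref{eq:eigen} requires $p\ge4\theta+2$. Testing on rectangles lowers this threshold to $6\theta$.

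The second application answers the question of \cite{OWY26}.

\begin{theorem}\label{thm:broad}
Suppose that $\mu(B(x,r))\le r$ for all $x$ and all $r\ge1$. If $A\ge C(\log R)^2$, then
\begin{equation}\label{eq:broad}
 \|\Br_AE_Rf\|_{L^3(\mu)}\le C_\eps K^CR^\eps\|f\|_2 .
\end{equation}
\end{theorem}

By H\"older's inequality, \eqref{eq:Wu} therefore holds with $\alpha=1/6$ for every H\"ormander operator. The case of the parabola is \cite[Conjecture~1.5]{ZZ26}, and the examples in \cite{Wu25,ZZ26} show that $1/6$ cannot be lowered there. We do not know whether it can be lowered for the circle. The other thresholds above are also optimal.

\begin{example}[Sharpness]
On the round sphere, the power of $R$ in \eqref{eq:eigen} cannot be reduced, and \eqref{eq:eigen} fails by a power of $R$ when $p<6\theta$. For the parabola and $1/4\le\theta<1/2$, estimate \eqref{eq:main-theta} fails by a power of $R$ when $6\theta\le p<12\theta/(1+2\theta)$.
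\end{example}

An $L^2$-normalized zonal harmonic has size $R^{1/2}$ near its pole, where we may place mass $R^{-2\theta}$. A highest weight harmonic has size $R^{1/4}$ on the $R^{-1/2}$-neighborhood of the equator. Spreading mass $cR^{-\theta/2}$ uniformly over this neighborhood gives an admissible measure, and the norm is $\sim R^{1/4-\theta/(2p)}$. This proves the first two claims.

For the last claim we use the lattice construction of \cite{BBCRV07}. Let $\phi=x_1\xi+x_2\xi^2$ and $N=\lfloor R^{(2-2\theta)/3}\rfloor$. Let $f$ be the indicator of the $c/R$-neighborhood of $N^{-1}\Z\cap[0,1]$, and let $\mu$ be counting measure on $(2\pi N\Z\times2\pi N^2\Z)\cap B(0,R)$. Its total mass is $\sim R^{2\theta}$, and
\[
 \mu(P)\lesssim(1+r_1/N)(1+r_2/N^2)\lesssim(r_1r_2)^\theta,\qquad 1\le r_1\le r_2\lesssim R .
\]
On the lattice $|E_Rf|\sim N/R\sim\|f\|_2^2$. Hence $\int|E_Rf|^p\dd\mu\sim R^{2\theta-p(1+2\theta)/6}\|f\|_2^p$.

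\subsection{Outline of the proof}

Like \cite{WW24,Wu25,ZZ26}, we combine Furstenberg estimates, decoupling and induction on scales. The quantity on which we induct is different. Estimate \eqref{eq:main} is linear, and it is invariant both under restriction to a smaller ball and under parabolic rescaling. Conditions comparing the mass of a rectangle with a power of its area go back to Oberlin \cite{Ob03} on the frequency side. Related tube conditions on weights appear in \cite{CIW24}, and a capacity defined by ellipses is used for the three-dimensional restriction problem in \cite{OAI26}.

Suppose that at each point of a level set we select $H$ frequency intervals of the same length. The triangle inequality costs $H^2$ in \eqref{eq:main}. However, a set cannot be concentrated in rectangles of many directions at once, and the two-ends Furstenberg estimate recovers a factor $H^{-1/2}$. This is done in Section~\ref{sec:narrow}. It allows us to discard the most crowded intervals through each point, at every scale.

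We then select one scale from the branching of the level set and of the wave packets. At that scale, the Furstenberg set theorem bounds the number of remaining tubes through a typical square. If one of the two branching exponents is below $3/2$, this bound closes the induction. Otherwise we finish with a version of refined decoupling in which the discarded tubes depend on the point, proved in Section~\ref{sec:pruning}.

\section{Preliminaries}

We write $B_R=B(0,R)$, and $\#X$ is the number of elements of $X$. The notation $a\lessapprox a'$ means that $a\le C_\eps R^\eps a'$ for all $\eps>0$. Unless they are called absolute, constants may depend on the family of phases and on the integer $m$ fixed below. A finite set $X$ is identified with its counting measure, and $[X]=[X]_{1/2}$.

\subsection{Some reductions}\label{sec:reductions}

Let $\phi_0(x,\xi)=x_1\xi+x_2\xi^2/2$.

\begin{definition}
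A smooth phase $\phi$ on $\R^2\times[-2,2]$ is normalized if $\phi(0,\cdot)=0$ and $|\partial_\xi^j\nabla_x(\phi-\phi_0)|\le1/100$ for $0\le j\le3$. A family of normalized phases is bounded if each partial derivative of $\nabla_x\phi$ is bounded on $\R^2\times[-2,2]$, uniformly over the family.
\end{definition}

For a normalized phase we call $\Phi=R\phi(\cdot/R,\cdot)$ its version at scale $R$, and we write $Ef(x)=\int e^{i\Phi(x,\xi)}f(\xi)\dd\xi$. Rectangles have directions in $[-2,2]$.

Fix $x,x'$ and put $v(\xi)=y_\xi(x)-y_\xi(x')$. The function $v$ and its first two derivatives differ by at most $|x-x'|/100$ from those of $(x_1-x_1')+\xi(x_2-x_2')$. Separating the cases $|x_2-x_2'|\ge|x-x'|/10$ and $|x_2-x_2'|<|x-x'|/10$, we obtain, with absolute constants,
\begin{equation}\label{eq:geometry}
\begin{gathered}
 |v(\xi)|+|v'(\xi)|\sim|x-x'|,\qquad |v''(\xi)|\le|x-x'|,\\
 |v(\xi)|+|v(\xi')|\gtrsim|\xi-\xi'|\,|x-x'| .
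\end{gathered}
\end{equation}
In particular $(y_\xi,z_\xi)$ is a bi-Lipschitz diffeomorphism of $\R^2$. Hence
\begin{equation}\label{eq:balls}
 \#(X\cap B(x,r))\lesssim[X]\,r,\qquad r\ge1 .
\end{equation}

\begin{lemma}[Rescaling]\label{lem:rescale}
For every bounded family $\cF$ there are $\rho_0\in(0,1/4]$ and a bounded family $\cF'$ such that the following holds for $\phi\in\cF$, $R\ge1$ and $x_0\in\R^2$.

\textup{(a)} If $1\le r\le R$, then $\Phi(x_0+x,\xi)-\Phi(x_0,\xi)$ is the version at scale $r$ of a phase in $\cF'$. Its rectangles are translates of those of $\Phi$.

\textup{(b)} Let $|\xi_0|\le3/2$ and $R^{-1/2}\le\rho\le\rho_0$, and put
\[
 Lx=\bigl(\rho(y_{\xi_0}(x)-y_{\xi_0}(x_0)),\ \rho^2(z_{\xi_0}(x)-z_{\xi_0}(x_0))\bigr).
\]
There is a phase in $\cF'$ whose operator $E'$ at scale $\rho^2R$ satisfies
\[
 |Ef(x)|=\rho^{1/2}|E'g(Lx)|,\qquad g(\eta)=\rho^{1/2}\bigl(e^{i\Phi(x_0,\cdot)}f\bigr)(\xi_0+\rho\eta),
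\]
whenever $\supp f\subseteq[\xi_0-\rho,\xi_0+\rho]$. The preimage under $L$ of an $r_1\times r_2$ rectangle with direction $\eta$ is a $\rho^{-1}r_1\times\rho^{-2}r_2$ rectangle with direction $\xi_0+\rho\eta$.
\end{lemma}

\begin{proof}
In (a) the new phase has gradient $(\nabla_x\phi)((x_0+rx)/R,\xi)$, so the claim is immediate. In (b) define
\[
 \Phi'(Lx,\eta)=\Phi(x,\xi_0+\rho\eta)-\Phi(x,\xi_0)-\Phi(x_0,\xi_0+\rho\eta)+\Phi(x_0,\xi_0).
\]
The statements about $E'$ and about rectangles follow by substitution and by differentiation in $\eta$. Let $F=(\partial_\xi\phi,\partial_\xi^2\phi)(\cdot,\xi_0)$ and $G(w)=F^{-1}(F(x_0/R)+(\rho w_1,w_2))$. By Taylor's formula, $\Phi'$ is the version at scale $\rho^2R$ of
\begin{equation}\label{eq:taylor}
 \phi_0(w,\eta)+\frac{\rho\eta^3}2\int_0^1(1-s)^2\bigl[\partial_\xi^3\phi(G(w),\xi_0+s\rho\eta)-\partial_\xi^3\phi(G(0),\xi_0+s\rho\eta)\bigr]\dd s .
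\end{equation}
The derivatives of $G$ of positive order are bounded. Hence the $w$-gradient of the second term, and each of its derivatives, is $O(\rho)$.
\end{proof}

The same computation normalizes a general phase near any point of $\supp b$. Indeed, $F$ is a local diffeomorphism by \eqref{eq:CS}. We multiply the second term of \eqref{eq:taylor} by a cutoff in $w$ and take $\rho$ to be a small constant. Side lengths of rectangles change by constant factors only. By a partition of unity, it suffices to prove Theorems~\ref{thm:main} and~\ref{thm:broad} for a normalized phase, with $\supp f\subseteq[-1/2,1/2]$ and $\supp\mu\subseteq B_R$. In Theorem~\ref{thm:broad} this changes $A$ and $K$ by constant factors. In linear estimates we remove the amplitude by expanding it in a Fourier series in $x$. These reductions are uniform when $\phi$ and $b$ range over bounded subsets of $C^\infty$, with supports in a fixed compact set and with \eqref{eq:CS} holding uniformly.

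For a bounded family $\cF$, let $\mathbf A_\cF(R)$ be the least constant such that
\begin{equation}\label{eq:def-A}
 \lambda^3\#X\le\mathbf A_\cF(R)\,[X]\,\|f\|_2^3
\end{equation}
whenever $\phi\in\cF$, $\supp f\subseteq[-1,1]$, and $|Ef|\ge\lambda$ on a finite set $X\subseteq B_R$. Put
\[
 \beta=\sup_\cF\ \limsup_{R\to\infty}\frac{\log\mathbf A_\cF(R)}{\log R}.
\]
By \eqref{eq:balls}, $0\le\beta\le1$. For every bounded family we have $\mathbf A_\cF(r)\lessapprox r^\beta$ when $1\le r\le R$. By Lemma~\ref{lem:rescale}(a), this bound applies on any ball of radius $O(r)$. Everything will follow from the next statement.

\begin{proposition}\label{prop:main}
$\beta=0$.
\end{proposition}

\subsection{Wave packet decomposition}\label{sec:packets}

Fix a large even integer $m$. Assume that $R=K^m$, where $K$ is a large power of two, unrelated to the parameter of the broad operator. Let $\|f\|_2=1$ and $\supp f\subseteq[1/4,3/4]$.

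Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\chi(\cdot-k)^2=1$. Expanding each function $f\cdot\chi(R^{1/2}\,\cdot-k)$ in a Fourier series gives $f=\sum_Tf_T$, where
\[
 f_T(\xi)=c_T\,\chi(R^{1/2}(\xi-\xi_T))e^{-iv_T\xi},\qquad T=(\xi_T,v_T)\in R^{-1/2}\Z\times R^{1/2}\Z .
\]
Plancherel's theorem and integration by parts give the following properties.
\begin{itemize}
\item[\textbf{WP1}] $\|\sum_{T\in\bW}f_T\|_2^2\lesssim\sum_{T\in\bW}\|f_T\|_2^2\lesssim1$ for every collection $\bW$.
\item[\textbf{WP2}] $|Ef_T(x)|\lesssim_NR^{-1/4}\|f_T\|_2\,(1+R^{-1/2}|y_{\xi_T}(x)-v_T|)^{-N}$ for $|x|\lesssim R$.
\end{itemize}

Let $J_*=m/2-2$. For $0\le j\le J_*$, a \emph{level $j$ interval} is a dyadic interval $\tau\subseteq[0,1)$ of length $K^{-j}$. We denote its center by $\xi_\tau$, and write $y_\tau,z_\tau$ for $y_{\xi_\tau},z_{\xi_\tau}$. A \emph{level $j$ block over $\tau$} is a set $\square=\tau\times V$, where $V$ is a dyadic interval of length $K^{-j}R$. We also say that $\square$ lies over every interval containing $\tau$. Once a collection $\bW$ is fixed, we count only blocks which meet it, and we put
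\[
 f_\square=\sum_{T\in\bW\cap\square}f_T,\qquad f_\tau=\sum_{T\in\bW,\ \xi_T\in\tau}f_T .
\]
Since $K^{-j}R\ge K^2R^{1/2}$, WP2 implies a third property.
\begin{itemize}
\item[\textbf{WP3}] Let $x\in B_R$ and let $\tau$ have level $j$. The sum of $|Ef_\square(x)|$ over the blocks $\square=\tau\times V$ with $\dist(y_\tau(x),V)>10K^{-j}R$ is $O(R^{-100})$.
\end{itemize}

\subsection{Main tools}

We need decoupling only on balls where the phase is essentially linear. Passing from such balls to variable coefficients by iteration is the method of \cite{BHS20}.

\begin{lemma}\label{lem:dec}
Let $E$ be the operator at scale $r\ge K^6$ of a phase in a bounded family, and let $0<\eps<1$. Let $g=\sum_\iota g_\iota$, where the $g_\iota$ are supported in boundedly overlapping subintervals of $[-1,1]$ of length $2/K$. Then, up to errors $O_{N,\eps}(K^{-N}\sum_\iota\|g_\iota\|_2)$,
\[
 \|Eg\|_{L^6(B_{K^2})}\lesssim_\eps K^\eps\Bigl(\sum_\iota\|Eg_\iota\|_{L^6(B_{K^{2+\eps}})}^2\Bigr)^{1/2},\qquad
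 |Eg(0)|\lesssim\|Eg\|_{L^6(B_{K^\eps})} .
\]
\end{lemma}

\begin{proof}
Let $\gamma(\xi)=\nabla_x\phi(0,\xi)$. This curve is close to a parabola in $C^3$. Let $\psi$ be a smooth bump adapted to $B_{K^{2+\eps}}$ and equal to one on the concentric ball of half the radius. As a function of $x/K^{2+\eps}$, the difference $\Phi(x,\xi)-x\cdot\gamma(\xi)$ has bounded derivatives of all orders on $\supp\psi$. Thus, up to an admissible error, $\psi Eg_\iota$ has Fourier support in the $K^{-2}$-neighborhood of $\gamma(\supp g_\iota)$. The first bound now follows from the $\ell^2$ decoupling theorem \cite{BD15}. For the second, use a bump adapted to $B_{K^\eps}$ and Bernstein's inequality.
\end{proof}

A family $\cG$ in the unit ball of $C^2[-2,2]$ is \emph{$\mathfrak T$-transversal} if
\[
 |g(\eta)-\tilde g(\eta)|+|g'(\eta)-\tilde g'(\eta)|\ge\mathfrak T^{-1}\|g-\tilde g\|_{C^2}
 \qquad(g,\tilde g\in\cG,\ |\eta|\le2).
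\]
A \emph{shading} assigns to each $g\in\cG$ a nonempty set $\cP(g)$ of dyadic $\delta$-squares in $[-1,1]^2$ which meet the graph of $g$. Let $|Y|_\delta$ be the $\delta$-covering number of a set $Y$ in a metric space. We call $Y$ a $(\delta,t,C)$-set if $|Y\cap B|_\delta\le C\varrho^t|Y|_\delta$ for all balls $B$ of radius $\varrho\in[\delta,1]$. We call it a Katz--Tao $(\delta,1,C)$-set if $|Y\cap B|_\delta\le C\varrho/\delta$ for all such balls.

The next theorem is the curvilinear form, due to Orponen, Py\"or\"al\"a and Yi, of the Furstenberg set theorem of Ren and Wang \cite{RW23}.

\begin{theorem}[{\cite[Theorem~1.11]{OPY25}}]\label{thm:furstenberg}
Given $s\in(0,1]$, $t\in[0,2]$, $\mathfrak T\ge1$ and $\kappa>0$, there is $\eps_*>0$ such that the following holds for small dyadic $\delta$. Let $\cG$ be a nonempty $\mathfrak T$-transversal $(\delta,t,\delta^{-\eps_*})$-set. Suppose that each $\cP(g)$ is a $(\delta,s,\delta^{-\eps_*})$-set of at least $M$ squares. Then
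\[
 \#\bigcup_{g\in\cG}\cP(g)\ge\delta^\kappa\,\delta^{-\min\{t,(s+t)/2,1\}}M .
\]
\end{theorem}

We also use the curvilinear form of the two-ends estimate of Wang and Wu \cite{WW24}. It is the case $t=1$ of the main theorem of O'Regan, Wu and Yi.

\begin{theorem}[\cite{OWY26}]\label{thm:twoends}
Given $0<\eps_2<\eps_1<1$, $\eps>0$ and $\mathfrak T,C\ge1$, the following holds for small dyadic $\delta$. Let $\cG$ be a $\delta$-separated, $\mathfrak T$-transversal, Katz--Tao $(\delta,1,C)$-set. Suppose that $\#\cP(g)\ge M$ for each $g$, and that no $\delta^{\eps_1}$-ball meets more than $\delta^{\eps_2}\#\cP(g)$ squares of $\cP(g)$. Then
\[
 \#\bigcup_{g\in\cG}\cP(g)\ge\delta^{\eps+\eps_1/2}\,\delta^{1/2}M^{3/2}\#\cG .
\]
\end{theorem}

In both applications, the graphs will represent points of physical space.

\begin{lemma}\label{lem:dual}
Let $\omega>0$ and $|\xi_0|+2\omega\le2$. Let $B$ be an $\omega r\times r$ rectangle with direction $\xi_0$, and fix $x_B\in B$. For a small absolute constant $c$, the functions
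\[
 g_x(\eta)=\frac c{\omega r}\bigl(y_{\xi_0+\omega\eta}(x)-y_{\xi_0+\omega\eta}(x_B)\bigr),\qquad x\in B,
\]
have $C^2$ norm at most $1/2$ and form a transversal family with an absolute constant. Moreover,
\begin{equation}\label{eq:dual}
 \|g_x-g_{x'}\|_{C^2}\sim\frac{|y_{\xi_0}(x)-y_{\xi_0}(x')|}{\omega r}+\frac{|z_{\xi_0}(x)-z_{\xi_0}(x')|}r .
\end{equation}
\end{lemma}

\begin{proof}
With $v$ as in \eqref{eq:geometry}, we have $\omega^{-1}|v(\xi)|+|v'(\xi)|\sim\omega^{-1}|v(\xi)|+|x-x'|$. Since $|v'|\lesssim|x-x'|$, this quantity changes by at most a constant factor on $|\xi-\xi_0|\le2\omega$. It also dominates $\omega|v''|$. All the claims follow.
\end{proof}

\section{Rectangle counting and the narrow estimate}\label{sec:narrow}

For an interval $\tau$ of length $\rho$, define $[X]^\tau$ in the same way as $[X]$, but using only $r_1\times r_2$ rectangles with $r_1\le\rho r_2$ and with direction within $2\rho$ of $\xi_\tau$. If $L$ is the map of Lemma~\ref{lem:rescale}(b) with $\xi_0=\xi_\tau$, then
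\begin{equation}\label{eq:cap-rescale}
 [LX]\le\rho^{-3/2}[X]^\tau .
\end{equation}
We first show that $[X]^\tau$ is typically smaller than $[X]$ when many intervals are used at each point. We then insert this gain into the induction hypothesis.

\subsection{Rectangle counting}

\begin{lemma}\label{lem:counting}
Let $1\le j\le J_*$ and let $X\subseteq B_R$ be finite. For each $x\in X$ let $\cI(x)$ be a set of $H$ level $j$ intervals. There are sets $X_\tau\subseteq\{x\in X:\tau\in\cI(x)\}$ such that
\[
 \sum_\tau\#X_\tau\gtrapprox H\#X,\qquad [X_\tau]^\tau\lessapprox H^{-1/2}[X].
\]
\end{lemma}

\begin{proof}
Write $\rho=K^{-j}$. We fix a small $\kappa>0$ and prove the bounds with losses $R^{O(\kappa)}$ for large $R$. We may assume $H\ge R^{3\kappa}$, since otherwise no point needs to be removed.

\textbf{Step 1.} Non-concentration of the directions. For each $x$, choose a dyadic interval $\sigma$ with $\rho\le|\sigma|\le1/16$ which maximizes $|\sigma|^{-\kappa}\#\{\tau\in\cI(x):\tau\subseteq\sigma\}$. Keep only the intervals of $\cI(x)$ which lie in $\sigma$. At least $R^{-\kappa}H/16$ of them remain. After pigeonholing, $|\sigma|=\rho_1$ and $H_1\le\#\cI(x)<2H_1$ for all $x$, where $H_1\gtrsim R^{-\kappa}H$. Each $\tau$ lies in just one interval $\sigma$ of this length, so we may treat the different $\sigma$ separately. From now on $\sigma$ is fixed. We have $\rho/\rho_1\le H_1^{-1}\le R^{-\kappa}$. By maximality,
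\begin{equation}\label{eq:nonconc}
 \#\{\tau\in\cI(x):\tau\subseteq\sigma'\}\le(|\sigma'|/\rho_1)^\kappa\,\#\cI(x)
\end{equation}
for all dyadic $\sigma'\subseteq\sigma$ of length at least $\rho$.

\textbf{Step 2.} Removing heavy rectangles. Put $\Lambda=R^{2\kappa}H_1^{-1/2}[X]$. For each $\tau$, start from $\{x:\tau\in\cI(x)\}$. Consider the rectangles allowed in $[\,\cdot\,]^\tau$ which have dyadic sides $r_1\le r_2\lesssim R$. Whenever such a rectangle contains more than $\Lambda(r_1r_2)^{1/2}$ remaining points, select it and remove these points. Let $X_\tau$ be what is left at the end. Then $[X_\tau]^\tau\lesssim\Lambda$.

There are $O((\log R)^2)$ pairs $(r_1,r_2)$. It suffices to show that each of them removes at most $(\log R)^{-3}H_1\#X$ pairs $(x,\tau)$. Suppose that this fails for $(r_1,r_2)$. Let $n$ be the number of selected rectangles of this size, summed over $\tau$. By construction,
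\begin{equation}\label{eq:few}
 n\le\frac{2H_1\#X}{\Lambda(r_1r_2)^{1/2}}=2R^{-2\kappa}\frac{H_1^{3/2}\#X}{[X](r_1r_2)^{1/2}} .
\end{equation}
There is a set $X^*$ of $\gtrsim(\log R)^{-3}\#X$ points, each of which is removed by these rectangles for $\gtrsim(\log R)^{-3}H_1$ intervals $\tau$.

\textbf{Step 3.} The two-ends estimate. Tile the plane by $4\rho_1r_2\times r_2$ rectangles $B$ with direction $\xi_\sigma$. By \eqref{eq:geometry}, each selected rectangle meets $O(1)$ tiles. Fix a tile $B$ and apply Lemma~\ref{lem:dual} with $\omega=4\rho_1$. Put $\delta=r_1/(\rho_1r_2)$, so that $R^{-1}\lesssim\delta\le\rho/\rho_1\le R^{-\kappa}$.

Identify $x\in X^*\cap B$ with the point $(g_x(0),g_x'(0))$. A dyadic square of side $\varrho\in[\delta,1]$ corresponds to a rectangle with sides $\sim\varrho\rho_1r_2$ and $\sim\varrho r_2$. It therefore contains $\lesssim\varrho\rho_1^{1/2}r_2[X]$ points. Choose a maximal subset having at most $\varrho/\delta$ points in every such square. Every point lies in a square for which equality holds, and the maximal such squares are disjoint. Passing to a separated subset, we obtain a $\delta$-separated Katz--Tao $(\delta,1,O(1))$-family $\cG\subseteq\{g_x:x\in X^*\cap B\}$ with
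\[
 \#\cG\gtrsim\frac{\#(X^*\cap B)}{\delta\rho_1^{1/2}r_2[X]} .
\]

Suppose that a selected rectangle with direction $\xi_\sigma+\omega\eta$ removes $x$. We put into $\cP(g_x)$ the dyadic $\delta$-square containing $(\eta,g_x(\eta))$. As $x$ varies, a given rectangle produces only $O(1)$ squares. For fixed $x$, a given square comes from only $O(1)$ intervals $\tau$, because $\delta\le\rho/\rho_1$. Thus $\#\cP(g_x)\gtrsim(\log R)^{-3}H_1$. Since $\delta^\kappa\gtrsim\rho/\rho_1$, \eqref{eq:nonconc} shows that a $\delta^\kappa$-ball meets a proportion at most $C(\log R)^3\delta^{\kappa^2}\le\delta^{\kappa^2/2}$ of $\cP(g_x)$.

We may now apply Theorem~\ref{thm:twoends} with $\eps_1=\kappa$, $\eps_2=\kappa^2/2$ and $\eps=\kappa/4$. Summing over $B$ and using $\delta^{1/2}\rho_1^{1/2}r_2=(r_1r_2)^{1/2}$, we get
\[
 n\gtrsim R^{-\kappa}\frac{H_1^{3/2}\#X}{[X](r_1r_2)^{1/2}} .
\]
This contradicts \eqref{eq:few}.
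\end{proof}

\subsection{The narrow estimate}

\begin{lemma}\label{lem:narrow}
Fix a collection $\bW$, and let $1\le j\le J_*$ and $\lambda\ge R^{-1}$. Suppose that for each point $x$ of a finite set $X\subseteq B_R$ there is a set $\cI(x)$ of at most $H$ level $j$ intervals with $\sum_{\tau\in\cI(x)}|Ef_\tau(x)|\ge\lambda$. Then
\begin{equation}\label{eq:narrow}
 \lambda^3\#X\lessapprox(K^{-2j}R)^\beta H^{3/2}[X]\sum_{\square\text{ of level }j}\|f_\square\|_2^3 .
\end{equation}
\end{lemma}

\begin{proof}
Order the terms of each sum by size and pigeonhole. We may then assume that $\#\cI(x)=H'\le H$ for all $x$, and that $|Ef_\tau(x)|\gtrapprox\lambda/H'$ for all $\tau\in\cI(x)$. Let $X_\tau$ be the sets given by Lemma~\ref{lem:counting}. By WP3, we can partition $X_\tau$ into sets $X_\square$, indexed by the blocks $\square=\tau\times V$, such that on $X_\square$ we have
\[
 |Ef_\square|\gtrapprox\lambda/H',\qquad\dist(y_\tau,V)\le10K^{-j}R .
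\]
Apply Lemma~\ref{lem:rescale}(b) with $\rho=K^{-j}$, $\xi_0=\xi_\tau$ and $x_0\in X_\square$. The set $LX_\square$ lies in a ball of radius $O(\rho^2R)$. By \eqref{eq:def-A} and \eqref{eq:cap-rescale},
\[
 (\lambda/H')^3\#X_\square\lessapprox(\rho^2R)^\beta[X_\tau]^\tau\|f_\square\|_2^3
 \lessapprox(\rho^2R)^\beta(H')^{-1/2}[X]\,\|f_\square\|_2^3 .
\]
Now sum over $\square$ and use $\sum_\square\#X_\square\gtrapprox H'\#X$.
\end{proof}

\section{Pruning and decoupling}\label{sec:pruning}

Throughout this section we fix a collection $\bW$ and a level $1\le J\le J_*$, and we put $\ell=K^{-J}R$. All blocks in this section have level $J$. We will discard blocks in a way which depends on the position, as in the pruning of \cite{GMW24}. To keep decoupling available, the decision to discard a level $j$ interval must be constant on long cells in its direction.

\subsection{Cells and pruning}

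Let $\tau$ have level $j\le J$. A \emph{$\tau$-cell} is the preimage under $(y_\tau,z_\tau)$ of a product of two dyadic intervals, of lengths $\ell$ and $K^j\ell$. Dilates $ac$ of a cell $c$ are taken in these coordinates. The cells of level $0$ are called \emph{squares} and are denoted by $Q$.

For each $\tau$-cell $c$ and each child $\tau'\subseteq\tau$ of level $j+1$, fix a $\tau'$-cell $c[\tau']$ which meets $c$. By \eqref{eq:geometry},
\begin{equation}\label{eq:cells}
 ac\subseteq Ca\,c[\tau'],\qquad a\ge1 .
\end{equation}
Starting from a square $Q$ which meets $B_R$ and iterating, we obtain a $\tau$-cell $c_\tau(Q)$ for every $\tau$ of level at most $J$. We consider only the pairs $(\tau,c)$ which arise in this way. Their cells lie in a ball $B_{O(R)}$.

If $\tau$ has level $J$, let $\bB(\tau,c)$ be the set of blocks $\tau\times V$ with $\dist(V,y_\tau(c))\le C_m\ell$. Let $\bB(Q)$ be the union of the sets $\bB(\tau,c_\tau(Q))$. By \eqref{eq:cells} and WP3, we can choose $C_m$ so that
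\begin{equation}\label{eq:local-blocks}
 Ef_\tau(x)=\sum_{\square\in\bB(\tau,c_\tau(Q))}Ef_\square(x)+O(R^{-100}),\qquad x\in Q\cap B_R .
\end{equation}
Each $\bB(\tau,c)$ has $O(1)$ elements, and
\begin{equation}\label{eq:near}
 \dist(y_\tau(x),V)\lesssim\ell\qquad\text{for }x\in Q,\quad\tau\times V\in\bB(Q).
\end{equation}

Now let positive integers $M_0,\dots,M_J$ be given. We define numbers $h(\tau,c)$, starting at level $J$ and moving towards level $0$:
\[
 h(\tau,c)=
 \begin{cases}
 \min\{M_J,\ \#\bB(\tau,c)\}&\text{at level }J,\\
 \min\{M_j,\ \sum_{\tau'}h(\tau',c[\tau'])\}&\text{at level }j<J .
 \end{cases}
\]
Here $\tau'$ runs over the children of $\tau$. Call a level $j$ pair $(\tau,c)$ \emph{full} if $h(\tau,c)=M_j$. For a full pair put $\bS(\tau,c)=\varnothing$. For any other pair put $\bS(\tau,c)=\bB(\tau,c)$ at level $J$, and $\bS(\tau,c)=\bigcup_{\tau'}\bS(\tau',c[\tau'])$ at lower levels. Finally, write
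\[
 \bS(Q)=\bS([0,1),Q),\qquad f_Q=\sum_{\square\in\bS(Q)}f_\square ,
\]
and call $Q$ full if $([0,1),Q)$ is full.

\begin{lemma}\label{lem:pruning}
\textup{(a)} If $Q$ is full, then $\bB(Q)$ contains a set of $M_0$ blocks, at most $M_j$ of which lie over any one level $j$ interval, for every $j\le J$.

\textup{(b)} If $Q$ is not full, there are sets $\cI_j(Q)$ of level $j$ intervals such that
\begin{equation}\label{eq:cut}
 \#\bS(Q)+\sum_{j=1}^JM_j\,\#\cI_j(Q)<M_0
\end{equation}
and, on $Q\cap B_R$,
\begin{equation}\label{eq:split}
 \sum_{T\in\bW}Ef_T=Ef_Q+\sum_{j=1}^J\sum_{\tau\in\cI_j(Q)}Ef_\tau+O(R^{-99}).
\end{equation}
Moreover, on $Q\cap B_R$ the function $Ef_Q$ is, up to $O(R^{-99})$, a sum of fewer than $M_0$ functions $Ef_\tau$ of level $J$.
\end{lemma}

\begin{proof}
We claim that for every integer $0\le n\le h(\tau,c_\tau(Q))$ one can choose $n$ blocks of $\bB(Q)$ over $\tau$ which obey the bounds in (a) on all subintervals of $\tau$. This is clear at level $J$. At lower levels, distribute $n$ among the children and use induction. Taking $\tau=[0,1)$ proves (a).

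For (b), consider the maximal intervals $\tau$ for which $(\tau,c_\tau(Q))$ is full, and let $\cI_j(Q)$ consist of those of level $j$. Then $\bS(Q)$ is the union of the sets $\bB(\tau,c_\tau(Q))$ over the level $J$ intervals which lie in none of them. Unwinding the recursion shows that the left side of \eqref{eq:cut} equals $h([0,1),Q)$. The remaining statements follow from \eqref{eq:local-blocks}.
\end{proof}

\subsection{Decoupling after pruning}

Refined decoupling \cite{GIOW20,ILX22} counts all tubes through a square. We need to count only the tubes which survive there. The iteration of \cite{GIOW20} adapts to this situation because pruning is constant on cells.

\begin{lemma}\label{lem:pruned-dec}
Let $J=J_*$, and let $X\subseteq B_R$ be a finite set which meets no full square. Then
\[
 \sum_Q\sum_{x\in X\cap Q}|Ef_Q(x)|^6\lessapprox[X]\Bigl(K^{12}M_0^2\sum_\square\Bigl(\sum_{T\in\bW\cap\square}\|f_T\|_2^2\Bigr)^3+R^{-50}\Bigr).
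\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:dec} only $R^{O(1)}$ times, so its errors are absorbed by the last term, and we omit them. Put $n_{\tau,c}=\#\bS(\tau,c)$ and $F_{\tau,c}=\sum_{\square\in\bS(\tau,c)}Ef_\square$. For $a\ge1$ let
\[
 \mathcal E_j(a)=\sum_{(\tau,c)}n_{\tau,c}^{-2}\int_{ac}|F_{\tau,c}|^6 ,
\]
where the sum is over the level $j$ pairs with $n_{\tau,c}>0$. By the pointwise bound in Lemma~\ref{lem:dec}, \eqref{eq:balls} and \eqref{eq:cut}, the left side in the lemma is $\lessapprox[X]M_0^2\mathcal E_0(2)$.

Let $(\tau,c)$ have level $j<J$ and $n_{\tau,c}>0$. Abbreviate $F_{\tau'}=F_{\tau',c[\tau']}$ and $n_{\tau'}=n_{\tau',c[\tau']}$, and ignore children with $n_{\tau'}=0$. Then $F_{\tau,c}=\sum F_{\tau'}$ and $n_{\tau,c}=\sum n_{\tau'}$. Cover $ac$ by a grid of rectangles $P$ with direction $\xi_\tau$ and sides comparable to $K^{j+2}$ and $K^{2j+2}$. Lemma~\ref{lem:rescale} takes $P$ into $B_{K^2}$, and the new scale is $K^{m-2j}\ge K^6$. Lemma~\ref{lem:dec} and H\"older's inequality give
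\[
 \int_P|F_{\tau,c}|^6\lesssim K^{6\eps}\Bigl(\sum_{\tau'}\|F_{\tau'}\|_{L^6(CK^\eps P)}^2\Bigr)^3
 \le K^{6\eps}n_{\tau,c}^2\sum_{\tau'}n_{\tau'}^{-2}\int_{CK^\eps P}|F_{\tau'}|^6 .
\]
Since $\ell\ge K^{j+5}$, the sets $CK^\eps P$ lie in $2ac$. They have overlap $O(K^{2\eps})$. For a fixed pair $(\tau',c')$, the sets $2ac$ with $c[\tau']=c'$ have overlap $O(a^2)$, and they lie in $Cac'$ by \eqref{eq:cells}. Summing over $P$ and then over $(\tau,c)$, we find $\mathcal E_j(a)\lessapprox_a\mathcal E_{j+1}(Ca)$.

After $J\le m$ steps we reach level $J$. There $n_{\tau,c}\lesssim1$, and each block belongs to $O(1)$ sets $\bS(\tau,c)$. Hence
\[
 \mathcal E_0(2)\lessapprox\sum_\square\|Ef_\square\|_{L^6(B_{O(R)})}^6 .
\]
By WP2, $\|Ef_T\|_{L^6(B_{O(R)})}\lesssim\|f_T\|_2$. A block of level $J_*$ contains $O(K^4)$ packets, so the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Proofs of the main theorems}

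\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose that $\beta>0$. Choose $\kappa\le\beta/20$ with $1/\kappa$ an even integer. Let $\eps_*\in(0,1)$ be admissible in Theorem~\ref{thm:furstenberg} for this $\kappa$, for the absolute transversality constant of Lemma~\ref{lem:dual}, and for the finitely many pairs
\[
 t\in\kappa\Z\cap[0,3/2],\qquad s=t/3+\kappa .
\]
Fix an integer $q\ge10/\eps_*$, and an even $m\ge100/\beta$ with $J_*\ge q^{3/\kappa+1}$. These choices depend only on $\beta$. We will show that
\begin{equation}\label{eq:goal}
 \mathbf A_\cF(R)\lessapprox R^{\beta-\beta/(2m)}
\end{equation}
for every bounded family $\cF$, which contradicts the definition of $\beta$.

Let $\phi,f,X,\lambda$ be as in \eqref{eq:def-A}, with $\|f\|_2=1$. By Lemma~\ref{lem:rescale}, applied with constant ratios, we may assume that $\supp f\subseteq[1/4,3/4]$ and that $R=K^m$ with $K$ a large power of two. By \eqref{eq:balls} we may assume $\lambda\ge R^{-1/3}$. It suffices to prove $\lambda^3\#X\lessapprox R^\beta K^{-\beta/2}[X]$.

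\textbf{Step 1.} Dyadic pigeonholing. Discard the packets with $|v_T|>10R$ or $\|f_T\|_2<R^{-200}$. Sort the others by the dyadic size of $\|f_T\|_2$. Then sort them by the number of packets in their block, proceeding from level $J_*$ to level $0$. This gives $(\log R)^{O(1)}$ classes. For one class $\bW$, we have $|\sum_{T\in\bW}Ef_T|\gtrapprox\lambda$ on $\gtrapprox\#X$ points of $X$.

Refine this set of points in the same way, using the nested dyadic grids of side $K^{-j}R$ in the coordinates $(y_{1/2},z_{1/2})$. We keep the names $X$ and $\lambda$. Now, for each $j\le J_*$, the grid squares of side $K^{-j}R$ which meet $X$ contain comparable numbers of points. Let $K^{D_j}$ be the number of these squares, and let $K^{N_j}$ be the number of level $j$ blocks. By WP1,
\begin{equation}\label{eq:energy}
 \|f_\square\|_2^2\lesssim\sum_{T\in\bW\cap\square}\|f_T\|_2^2\lesssim K^{-N_j}\qquad(\square\text{ of level }j).
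\end{equation}
Also $0\le D_j,N_j\le3j$ for $j\ge1$.

\textbf{Step 2.} Choosing the scale. The numbers
\[
 t_k=\min_{q^k\le j\le J_*}\frac{\min\{D_j,N_j\}}j,\qquad0\le k\le3/\kappa+1,
\]
are nondecreasing and lie in $[0,3]$. Choose $k$ with $t_{k+1}\le t_k+\kappa$, and put $j_0=q^k$. Let $t$ be the largest multiple of $\kappa$ not exceeding $\min\{t_k,3/2\}$, and let $s=t/3+\kappa$. Then
\begin{equation}\label{eq:frostman}
 D_j\ge tj,\qquad N_j\ge tj\qquad(j_0\le j\le J_*).
\end{equation}
If $t=3/2$, put $J=J_*$. If $t<3/2$, let $J$ attain the minimum which defines $t_{k+1}$, so that
\begin{equation}\label{eq:tight}
 \min\{D_J,N_J\}\le(t+2\kappa)J .
\end{equation}
In both cases $J\ge qj_0$. With $\delta=K^{-J}$, this gives $K^{2j_0}\le\delta^{-\eps_*/5}$.

We apply Section~\ref{sec:pruning} at level $J$, with
\[
 M=\bigl\lceil K^{N_J-2tJ/3+2\kappa J}\bigr\rceil,\qquad
 M_j=\begin{cases}M,&0\le j<j_0,\\ \lceil MK^{-sj}\rceil,&j_0\le j\le J.\end{cases}
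\]
By \eqref{eq:frostman}, $M\ge K^{sJ}$. Hence $M_j\le2MK^{-sj}$ for $j\ge j_0$.

\textbf{Step 3.} The incidence estimate. We claim that fewer than half of the $K^{D_J}$ squares meeting $X$ are full. Suppose not. Pick a point $x\in X$ in each of these full squares. Let $\cG$ consist of the corresponding functions $g_x$ of Lemma~\ref{lem:dual}, with $\xi_0=0$, $\omega=1$ and $r=3R$. By Step~1, \eqref{eq:dual} and \eqref{eq:frostman}, $\cG$ is a $(\delta,t,CK^{2j_0})$-set.

For each chosen $x$, take the $M$ blocks $\tau\times V$ given by Lemma~\ref{lem:pruning}(a). Let $\cP(g_x)$ consist of the dyadic $\delta$-squares containing the points $(\xi_\tau,g_x(\xi_\tau))$. Each $\tau$ occurs $O(1)$ times, so $\#\cP(g_x)\sim M$. The bounds $M_j$ show that $\cP(g_x)$ is a $(\delta,s,CK^{j_0})$-set. By \eqref{eq:near}, a given block produces only $O(1)$ squares as $x$ varies.

Since $t\le3/2$ and $s\ge t/3$, we have $\min\{t,(s+t)/2,1\}\ge2t/3$. Theorem~\ref{thm:furstenberg} gives
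\[
 K^{N_J}\gtrsim\delta^{\kappa-2t/3}M\ge K^{N_J+\kappa J},
\]
which is false for large $K$. This proves the claim. Losing a constant factor in $\#X$, we may assume that $X$ meets no full square.

\textbf{Step 4.} The discarded intervals. By \eqref{eq:cut}, $\cI_j(Q)$ is empty for $j<j_0$, and $\#\cI_j(Q)\le K^{sj}$ for $j\ge j_0$. Suppose that for some $j$ the level $j$ sum in \eqref{eq:split} has modulus $\gtrsim\lambda$ on a fixed proportion of $X$. Lemma~\ref{lem:narrow}, \eqref{eq:energy} and \eqref{eq:frostman} give
\[
 \lambda^3\#X\lessapprox R^\beta K^{-2\beta j}K^{3sj/2-N_j/2}[X]\le R^\beta K^{-(2\beta-3\kappa/2)j}[X],
\]
which suffices. We may therefore assume, again losing a constant factor in $\#X$, that $|Ef_Q|\gtrsim\lambda$ on $X\cap Q$ for every $Q$.

\textbf{Step 5.} The case $t<3/2$. There are two possibilities in \eqref{eq:tight}. If $N_J\le(t+2\kappa)J$, then $M\le2K^{(t/3+4\kappa)J}$. By the last statement of Lemma~\ref{lem:pruning}, we can apply Lemma~\ref{lem:narrow} at level $J$ with $H=M$. This yields
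\[
 \lambda^3\#X\lessapprox R^\beta K^{-2\beta J}M^{3/2}K^{-tJ/2}[X]\lesssim R^\beta K^{-(2\beta-6\kappa)J}[X].
\]
If $D_J\le(t+2\kappa)J$, we apply \eqref{eq:def-A} to $f_Q$ on each square, at scale $\delta R$. By WP1, \eqref{eq:cut} and \eqref{eq:energy}, we have $\|f_Q\|_2^2\lesssim MK^{-N_J}\lesssim K^{(2\kappa-2t/3)J}$. Summing over the squares gives
\[
 \lambda^3\#X\lessapprox(\delta R)^\beta K^{D_J}K^{(3\kappa-t)J}[X]\le R^\beta K^{-(\beta-5\kappa)J}[X].
\]
Both bounds suffice, since $\kappa\le\beta/20$.

\textbf{Step 6.} The case $t=3/2$. Now $J=J_*$, and $M^2K^{-2N_J}\lesssim K^{-2J+4\kappa J}\le K^4R^{2\kappa-1}$. Lemma~\ref{lem:pruned-dec} and \eqref{eq:energy} give
\[
 \lambda^6\#X\lessapprox K^{16}R^{2\kappa-1}[X].
\]
Multiply by $\#X\lesssim R[X]$ and take square roots. We obtain
\[
 \lambda^3\#X\lessapprox K^8R^\kappa[X]\le R^{\beta/2}[X].
\]
This proves \eqref{eq:goal}, and with it the proposition.
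\end{proof}

\subsection{The weighted estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:reductions}, we take $\phi$ in a bounded family, $\supp f\subseteq[-1/2,1/2]$, $\|f\|_2=1$ and $\supp\mu\subseteq B_R$. Then $|Ef|\le1$. We first remove the dependence on $R$ by the usual $TT^*$ argument. We claim that if $|Ef|\ge\lambda$ on a finite set $X\subseteq B_R$, then
\begin{equation}\label{eq:scale-free}
 \#X\lesssim_\eps\lambda^{-3-\eps}[X].
\end{equation}

Let $r=C\lambda^{-4}$ with $C$ large. If $r\ge R$, the claim follows from Proposition~\ref{prop:main}. Otherwise, divide $X$ into pieces $X_\nu$ using a grid of side $r$. Choose $\psi\in C_c^\infty(-1,1)$ equal to one on $[-1/2,1/2]$, and unimodular numbers $c_x$ with $c_xEf(x)\ge\lambda$. Put
\[
 G_\nu=\psi\sum_{x\in X_\nu}c_xe^{i\Phi(x,\cdot)},\qquad\text{so that}\qquad\lambda\#X\le\Bigl\|\sum_\nu G_\nu\Bigr\|_2 .
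\]
By \eqref{eq:geometry} and van der Corput's lemma, $|\langle G_\nu,G_{\nu'}\rangle|\lesssim r^{-1/2}\#X_\nu\#X_{\nu'}$ for nonadjacent grid squares. These terms total at most $(\lambda\#X)^2/2$. Proposition~\ref{prop:main} at scale $r$ is a weak $L^3$ bound on $X_\nu$, so duality gives $\|G_\nu\|_2\lesssim_\eps r^\eps[X]^{1/3}(\#X_\nu)^{2/3}$. Therefore
\[
 (\lambda\#X)^2\lesssim\sum_\nu\|G_\nu\|_2^2\lesssim_\eps r^{2\eps}[X]^{2/3}(\#X)^{4/3},
\]
which proves \eqref{eq:scale-free}.

For $\theta\ge1/2$, a geometric mean of the bounds $\#(X\cap P)\le\#X$ and $\#(X\cap P)\le[X]_\theta(r_1r_2)^\theta$ gives $[X]\le[X]_\theta^{1/(2\theta)}(\#X)^{1-1/(2\theta)}$. Thus \eqref{eq:scale-free} implies
\begin{equation}\label{eq:theta-count}
 \#X\lesssim_\eps\lambda^{-6\theta-\eps}[X]_\theta .
\end{equation}

Finally, consider the unit grid squares which meet $\{x\in B_R:|Ef(x)|\ge\lambda\}$, and choose one point of this set in each. By \eqref{eq:theta-count} with $\theta=1$, there are $O(\lambda^{-7})$ such squares. Those of $\mu$-mass at most $\lambda^7[\mu]_\theta$ therefore have total mass $O([\mu]_\theta)$. Every unit square has mass $O([\mu]_\theta)$, so the others fall into $O(\log(2/\lambda))$ classes according to their dyadic mass $w$. The points of one class form a set $X$ with $[X]_\theta\lesssim[\mu]_\theta/w$. Applying \eqref{eq:theta-count} to each class, we get
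\[
 \mu\{|Ef|\ge\lambda\}\lesssim_\eps\lambda^{-6\theta-\eps}[\mu]_\theta,\qquad0<\lambda\le1 .
\]
Integration in $\lambda$ proves \eqref{eq:main-theta} for $p>6\theta$. For $p=6\theta$, use this bound when $\lambda\ge R^{-1}$, and use $\mu(B_R)\lesssim R^{2\theta}[\mu]_\theta$ for smaller $\lambda$.
\end{proof}

The constants in this proof are uniform over bounded families. Both remaining proofs use this.

\subsection{Eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
We use Sogge's parametrix; see \cite[Section~5.1]{So17} or \cite{BGT07}. It gives
\[
 u(x)=R^{1/2}\int_{\mathcal M}e^{-iRd(x,w)}b_R(x,w)u(w)\dd w+O(\|u\|_2).
\]
Here $d$ is the Riemannian distance. The amplitudes $b_R$ are bounded in $C^\infty$ and supported where $c_1\le d(x,w)\le c_2$, for constants $0<c_1<c_2$ much smaller than the injectivity radius. The error term is harmless, since $\mu(\mathcal M)\lesssim1$ and $1/2-2\theta/p>0$.

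It suffices to work in a small normal coordinate ball about a point $x_0$. Write $w=\exp_{x_0}(r(\cos\xi,\sin\xi))$ and $\phi_r(x,\xi)=-d(x,w)$. Then $\nabla_x\phi_r(x_0,\xi)=(\cos\xi,\sin\xi)$. If the ball is small enough, \eqref{eq:CS} holds on it and $x\mapsto(\partial_\xi\phi_r,\partial_\xi^2\phi_r)$ is bi-Lipschitz, uniformly in $\xi$ and in $c_1/2\le r\le2c_2$.

By the first variation formula, $\partial_\xi\phi_r(x,\xi)$ is the inner product of $\partial_\xi w$ with the initial unit tangent of the geodesic from $w$ to $x$. Its level curves in $x$ are therefore geodesics. Consequently, the $R^{-1}$-dilate of an $r_1\times r_2$ rectangle for $\phi_r$ lies within $O(r_1/R)$ of a geodesic segment of length $O(r_2/R)$. Let $\mu_R$ be the image under $x\mapsto Rx$ of the restriction of $\mu$ to the ball. The hypothesis gives $[\mu_R]_\theta\lesssim R^{-2\theta}$.

Apply Theorem~\ref{thm:main} for each $r$ and use Minkowski's inequality. For $p>6\theta$, the $L^p(\mu)$ norm of the main term on the ball is
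\[
 \lesssim R^{1/2-2\theta/p}\int_{c_1/2}^{2c_2}\Bigl(\int_0^{2\pi}|u(w)|^2\dd\xi\Bigr)^{1/2}\dd r\lesssim R^{1/2-2\theta/p}\|u\|_2 .
\]
The endpoint is identical, with an additional factor $C_\eps R^\eps$.
\end{proof}

\subsection{The broad estimate}

\begin{proof}[Proof of Theorem~\ref{thm:broad}]
Here $K$ is again the parameter of the broad operator. We take the phase to be normalized, $\supp\mu\subseteq B_R$ and $\|f\|_2=1$. We may assume $A\lesssim K\le R^{1/2}$, since otherwise the estimate is trivial. Fix $\lambda>0$ and let $Y=\{x\in B_R:\Br_AE_Rf(x)\ge\lambda\}$.

Put $\Lambda=C_0K^{3/2}\log R$. For each $\sigma\in\Sigma$, start from $Y$ and consider the rectangles with dyadic sides $r_1\le r_2\lesssim R$ and with direction within $2/K$ of $\xi_\sigma$. Whenever the remaining part of $Y$ has mass greater than $\Lambda(r_1r_2)^{1/2}$ in such a rectangle, select the rectangle and remove that part. Let $Y_\sigma$ be what is left.

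Apply Lemma~\ref{lem:rescale}(b) with $\rho=1/K$ and $\xi_0=\xi_\sigma$. The image of $B_R$ is covered by $O(K)$ balls of radius $R/K^2$. Hence Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:good-part}
 \int_{Y_\sigma}|E_Rf_\sigma|^3\dd\mu\lessapprox K\Lambda .
\end{equation}

Fix a size $(r_1,r_2)$ and two intervals $\sigma,\sigma'$ whose centers are at least $5/K$ apart. A grid square $B$ of side $r_2$ meets at most $\mu(Y\cap CB)/(\Lambda(r_1r_2)^{1/2})$ selected rectangles of this size, for each of $\sigma$ and $\sigma'$. By \eqref{eq:geometry}, a rectangle for $\sigma$ and a rectangle for $\sigma'$ intersect in a set of diameter $O(Kr_1)$, and so of mass $O(Kr_1)$. The total mass of these intersections is therefore
\[
 \lesssim\sum_BKr_1\frac{\mu(Y\cap CB)^2}{\Lambda^2r_1r_2}\lesssim K\Lambda^{-2}\mu(Y).
\]
Sum over all sizes and all such pairs $\sigma,\sigma'$. If $C_0$ is large, the result is at most $\mu(Y)/2$.

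A point of $Y$ outside all these intersections is removed for only $O(1)$ intervals at each size, hence for $O((\log R)^2)<A$ intervals in all. It therefore lies in some $Y_\sigma$ for which $|E_Rf_\sigma|\ge\lambda$ at that point. By \eqref{eq:good-part}, $\lambda^3\mu(Y)\lessapprox K^2\Lambda$. Summing over dyadic $\lambda$ with $R^{-1}\le\lambda\lesssim1$ proves \eqref{eq:broad}, since smaller values contribute $O(R^{-2})$.
\end{proof}

\end{document}
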